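\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\big[\!\big[\,#1\,\big]\!\big]}

\title{Eventual smoothness and convergence of the Calabi flow}
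\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of any dimension, with a K\"ahler class containing an extremal metric. We prove that the Calabi flow from any metric in the class, continued through its singularities in the finite energy space $\Ec^2$, becomes smooth after a finite time and converges exponentially, modulo automorphisms, to an extremal metric. This proves Donaldson's conjecture on smooth convergence to a cscK metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calabi \cite{Cal82} proposed to find extremal and constant scalar curvature K\"ahler (cscK) metrics on a compact K\"ahler manifold $(X,\omega)$ by deforming an arbitrary metric along the flow
\begin{equation}\label{eq: flow}
\partial_t\f_t=S(\omega+dd^c\f_t)-\bar S.
\end{equation}
Here $S$ is the scalar curvature and $\bar S$ is its average. Chen conjectured that solutions exist for all time. Donaldson \cite{Don04} conjectured that they converge smoothly to a cscK metric, or to an extremal metric modulo automorphisms, whenever the class contains one.

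Both statements are true on curves \cite{Chr91}. In higher dimension, smooth convergence is known for initial data close to a canonical metric \cite{CH08,HZ12}, under curvature bounds along the flow \cite{He15,LWZ18}, and in special situations on surfaces \cite{FH12,LWZ26}. Following the estimates of Chen and Cheng \cite{CC1,CC2}, Li, Zhang and Zheng \cite{LZZ} reduced the curvature assumption to a uniform $L^p$ bound on $S$ with $p>\dim X$. Such bounds cannot hold in general: a solution on $\mathbb{CP}^{10}$ which blows up in finite time was recently constructed in \cite{OAI}. Thus Chen's conjecture fails, even in a cscK class.

The metric geometry of finite energy spaces gives a canonical way to pass through singularities. This geometry was developed by Darvas \cite{Dar15,Dar17} and extended to big and nef classes by Di Nezza and Lu \cite{DL20}. The flow \eqref{eq: flow} is the gradient flow of the K-energy for the distance $d_2$. Streets \cite{Str14,Str16} used this to define a \emph{weak Calabi flow}, which exists for all time and agrees with the smooth flow as long as the latter exists. Berman, Darvas and Lu \cite{BDL17,BDL20} realized it in $\Ec^2(X,\omega)$, and showed that in a cscK class it converges for the distance $d_1$. Their result gives no control on derivatives, even for a solution that is smooth for all time.

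In this paper we prove smooth convergence, with no assumption on the dimension, on the curvature along the flow, or on the symmetries of the initial metric.

\begin{mainthm}
Assume that $\{\omega\}$ contains an extremal metric. Let $\f_0$ be a K\"ahler potential, or more generally a finite energy potential whose Monge-Amp\`ere measure has density in $L^q$ for some $q>1$. Let $(\f_t)$ be the weak Calabi flow starting from $\f_0$.
\begin{itemize}
\item[(i)] There is $T<+\infty$ such that $(\f_t)_{t\geq T}$ is a smooth solution of \eqref{eq: flow}.
\item[(ii)] There are an extremal metric $\omega_\infty\in\{\omega\}$ and constants $c,C_k>0$ such that
$$
\|\rho_{-t}^*(\omega+dd^c\f_t)-\omega_\infty\|_{C^k}\leq C_ke^{-ct},\qquad t\geq T,\ k\in\mathbb N,
$$
where $(\rho_t)$ is the flow of the vector field $\re\nabla^{1,0}S(\omega_\infty)$.
\end{itemize}
If $\{\omega\}$ contains a cscK metric, then $\omega_\infty$ is cscK and $\rho_t={\rm id}$.
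\end{mainthm}

In particular, in a cscK class every solution of \eqref{eq: flow} that exists for all time converges smoothly. The singular solution of \cite{OAI} becomes smooth again and converges to a Fubini-Study metric, and it shows that one cannot take $T=0$. When the class has no cscK metric, the flow diverges and is weakly asymptotic to a geodesic ray along which the K-energy does not increase \cite{BDL17,CC2}. Together with the Main Theorem, this gives the alternative stated in \cite[Conjecture 1.1]{BDL17} for all large times. We make no claim on the size of the singular set before time $T$, nor on arbitrary initial data in $\Ec^2$.

Smoothness comes from the following result, valid in every K\"ahler class.

\begin{theorem}\label{thm: stability}
Let $(\psi_t)_{t\in[0,2]}$ be a smooth solution of \eqref{eq: flow}, and fix $q>1$, $\Lambda>0$. There is $\delta_0>0$ with the following property. If the Monge-Amp\`ere density of $\f_0\in\Ec^2$ has $L^q$ norm at most $\Lambda$ and $\delta:=d_2(\f_0,\psi_0)\leq\delta_0$, then the weak flow $(\f_t)$ is smooth on $[1,2]$, and $\|\f_t-\psi_t\|_{C^k}\leq C_k\delta^{1/2}$ there.
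\end{theorem}

The proof of the Main Theorem compares two rates. The $L^q$ norm of the volume form grows at most exponentially along the weak flow. The uniform distance from $\f_t$ to the nearest point of an orbit of extremal potentials depends only logarithmically on this norm, and is $o(t)$. Convexity of the K-energy then forces the $d_2$ distance to decay faster than any power of $t$. This is fast enough for a quantitative form of Theorem \ref{thm: stability}.

Several ideas are borrowed. We bound one geodesically convex functional along the gradient flow of another, as in the flow interchange method of Matthes, McCann and Savar\'e \cite{MMS09}. The convexity rests on the leafwise subharmonicity of the volume form, which also underlies \cite{BB17}. The regularity of the implicit time steps uses the estimates and the auxiliary Monge-Amp\`ere equation of \cite{CC1}. Theorem \ref{thm: stability} is proved by alternating a Caccioppoli and a Poincar\'e inequality, as in partial regularity theory for variational problems \cite{Eva86}.

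\medskip
\paragraph{\bf Organization of the paper.} Section \ref{sect: prelim} collects the background material. In Section \ref{sect: volume} we estimate the volume form along the weak flow. Theorem \ref{thm: stability} is proved in Section \ref{sect: regularity}, and the Main Theorem in Section \ref{sect: convergence}.

\section{Preliminaries}\label{sect: prelim}

The manifold $X$ is connected, of dimension $n$. We normalize $dd^c=i\partial\bar\partial$ and $\int_X\omega^n=1$, and we write $\omega_u=\omega+dd^cu$. Let $\Hc$ be the space of smooth K\"ahler potentials, and $\Cc$ the space of continuous $\omega$-psh functions. Then $\Hc$ is uniformly dense in $\Cc$. For $\psi\in\Hc$ we set
$$
\Delta_\psi=\tr_\psi dd^c,\quad S_\psi=\tr_\psi\Ric(\omega_\psi),\quad s_\psi=S_\psi-\bar S,\quad F_\psi=\log\frac{\omega_\psi^n}{\omega^n}.
$$
We write $P_\e=e^{\e\Delta_\omega}$ for the heat operator of $\omega$, and $D^+$ for the upper right derivative in time.

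\subsection{Finite energy spaces}
By \cite{Dar15,Dar17}, the completion of $\Hc$ for the Mabuchi distance $d:=d_2$ is the finite energy space $\Ec^2$. It is a CAT(0) space whose geodesics are the psh geodesics. One has $d_1\leq d$, $|\sup_Xu|\leq C(1+d_1(u,0))$, and
\begin{equation}\label{eq: I2}
C^{-1}d(u,v)^2\leq\int_X(u-v)^2(\omega_u^n+\omega_v^n)\leq Cd(u,v)^2.
\end{equation}
Convergence for $d$ implies weak convergence of the Monge-Amp\`ere measures. The Monge-Amp\`ere energy $E$, with $E(0)=0$, is affine along geodesics.

A $d$-bounded set is relatively compact in $L^1$, and its closure consists of functions with zero Lelong numbers. By the uniform Skoda theorem \cite{GZ17}, on such a set
\begin{equation}\label{eq: Skoda}
\int_Xe^{-Au}\omega^n\leq C_A\quad\text{for every }A>0.
\end{equation}

\subsection{Weak geodesics}
If $\gamma_0,\gamma_1\in\Cc$, the geodesic $(\gamma_t)_{t\in[0,1]}$ lies in $\Cc$, is convex in $t$, and satisfies $|\gamma_t-\gamma_0|\leq t\sup|\gamma_1-\gamma_0|$. If the endpoints are in $\Hc$, then by \cite{Chen00} it is the $C^1$ limit of the smooth solutions of
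\begin{equation}\label{eq: eps geodesic}
\big(\ddot\gamma_t-|\partial\dot\gamma_t|_{\gamma_t}^2\big)\omega_{\gamma_t}^n=\e\,\omega^n
\end{equation}
with the same endpoints. For these solutions $\gamma$, $d\gamma$, $\ddot\gamma$ and $dd^c\gamma_t$ are bounded independently of $\e$.

For $\psi\in C^2(X)$ with $\omega_\psi>0$ and $u\in\Cc$, let $\ell_\psi(u):=\dot\gamma_0$ be the initial velocity of the geodesic from $\psi$ to $u$. Thus
\begin{equation}\label{eq: ell bounds}
\inf_X(u-\psi)\leq\ell_\psi(u)\leq u-\psi.
\end{equation}
For $\psi\in\Hc$ we have (see \cite{Chen00,BDL20,DL20})
\begin{equation}\label{eq: ell moments}
\int_X\ell_\psi(u)\,\omega_\psi^n=E(u)-E(\psi),\qquad\int_X\ell_\psi(u)^2\omega_\psi^n=d(\psi,u)^2.
\end{equation}
If $(\psi_r)$ is a smooth path in $\Hc$ and $u\in\Hc$, then \cite{Chen00,CC02}
\begin{equation}\label{eq: first variation}
\frac12\frac{d}{dr}d(\psi_r,u)^2=-\int_X\dot\psi_r\,\ell_{\psi_r}(u)\,\omega_{\psi_r}^n.
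\end{equation}

\begin{lemma}\label{lem: log}
The map $(\psi,u)\mapsto\ell_\psi(u)$ takes values in $C^0(X)$ and is locally Lipschitz from $C^2\times C^0$ to $C^0$. For $\psi\in\Hc$,
\begin{equation}\label{eq: contraction}
\|\ell_\psi(u)-\ell_\psi(v)\|_{L^2(\omega_\psi^n)}\leq d(u,v).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma$ join $\psi$ to $u$, and let $(\psi',u')$ be close to $(\psi,u)$. Set $w=\psi'-\psi$ and $\e=C\|w\|_{C^2}$, with $C$ so large that $\psi+w/\e$ is $\omega$-psh. For a suitable constant $C'$, the curve
$$
(1-\e)\gamma_t+\e\psi+w-t\big(C'\e+\sup|u-u'|\big)
$$
is a subgeodesic which equals $\psi'$ at $t=0$ and lies below $u'$ at $t=1$. Hence $\ell_{\psi'}(u')\geq(1-\e)\ell_\psi(u)-C'\e-\sup|u-u'|$. By symmetry this gives the Lipschitz bound. The function $\ell_\psi(u)$ is continuous for smooth data, hence for all data.

It suffices to prove \eqref{eq: contraction} for $u,v\in\Hc$. Then $\gamma_t=\psi+t\ell_\psi(u)+o(t)$ uniformly. Approximate $\ell_\psi(u)$ uniformly by smooth functions, and use \eqref{eq: first variation} and the bound $d\leq\|\cdot\|_{C^0}$. This shows that the derivative of $d(\gamma_t,v)^2$ at $t=0$ is $-2\int\ell_\psi(u)\ell_\psi(v)\omega_\psi^n$. By the CAT(0) inequality, this derivative is at most $d(u,v)^2-d(\psi,v)^2-d(\psi,u)^2$. We conclude with \eqref{eq: ell moments}.
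\end{proof}

Thus $\ell_\psi(u)\in L^2$ is defined for all $u\in\Ec^2$ and is continuous in $(\psi,u)\in\Hc\times\Ec^2$. Formulas \eqref{eq: ell moments}, \eqref{eq: first variation} and \eqref{eq: contraction} remain valid on $\Ec^2$.

\subsection{The K-energy}
The K-energy $M$ has differential $v\mapsto-\int vs_\psi\omega_\psi^n$ at $\psi\in\Hc$. By \cite{BB17,BDL17} it extends to a lower semicontinuous, geodesically convex functional on $\Ec^2$, and every $u\in\Ec^2$ is a $d$-limit of K\"ahler potentials along which $M$ converges to $M(u)$. The subgradient inequality of \cite{BB17} therefore gives
\begin{equation}\label{eq: B}
B(\f,\psi):=M(\f)-M(\psi)+\int_Xs_\psi\,\ell_\psi(\f)\,\omega_\psi^n\geq0,\qquad\f\in\Ec^2,\ \psi\in\Hc.
\end{equation}

Let $\psi\in\Hc$, and let $\f\in\Cc$ satisfy $M(\f)<+\infty$. Write $u=\f-\psi$, $\omega_\f^n=f\omega_\psi^n$ and
$$
\Ent=\Ent(\f|\psi)=\int_X(f\log f-f+1)\,\omega_\psi^n.
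$$
An elementary comparison of the integrands gives
\begin{equation}\label{eq: entropy}
\int_X(1-\sqrt f)^2\omega_\psi^n+\int_{\{f\leq2\}}(f-1)^2\omega_\psi^n+\int_{\{f>2\}}f\,\omega_\psi^n\leq C\Ent.
\end{equation}
For a smooth closed real $(1,1)$-form $\alpha$ set
\begin{align*}
T_k&=\int_Xdu\wedge d^cu\wedge\omega_\f^k\wedge\omega_\psi^{n-1-k},&&0\leq k\leq n-1,\\
T_k(\alpha)&=\int_Xdu\wedge d^cu\wedge\alpha\wedge\omega_\f^k\wedge\omega_\psi^{n-2-k},&&0\leq k\leq n-2.
\end{align*}
The Aubin functionals are
$$
I=\int_Xu(1-f)\omega_\psi^n=\sum_kT_k,\qquad J=\int_X(u-\ell_\psi(\f))\omega_\psi^n=\sum_k\frac{n-k}{n+1}T_k.
$$
The Chen-Tian formula with base point $\psi$ reads
$$
M(\f)-M(\psi)=\Ent+\bar S\,(E(\f)-E(\psi))-\sum_{k=0}^{n-1}\int_Xu\Ric(\omega_\psi)\wedge\omega_\f^k\wedge\omega_\psi^{n-1-k}.
$$
Integrating by parts and using \eqref{eq: ell moments}, we obtain
\begin{equation}\label{eq: B formula}
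B(\f,\psi)=\Ent-\int_XS_\psi\,(u-\ell_\psi(\f))\,\omega_\psi^n+\sum_{k=0}^{n-2}(n-1-k)\,T_k(\Ric(\omega_\psi)).
\end{equation}

\begin{lemma}\label{lem: Caccioppoli}
With a constant $C$ depending only on $n$ and $\sup|\Ric(\omega_\psi)|_\psi$,
$$
\Ent(\f|\psi)+I\leq C\big(B(\f,\psi)+d(\f,\psi)^2\big).
$$
\end{lemma}

\begin{proof}
Since $u\geq\ell_\psi(\f)$ and $J\leq I$, formula \eqref{eq: B formula} gives $\Ent\leq B+CI$. Write $1-f=(1-\sqrt f)(1+\sqrt f)$. The Cauchy-Schwarz inequality, \eqref{eq: I2} and \eqref{eq: entropy} give $I\leq Cd(\f,\psi)\Ent^{1/2}$. The lemma follows.
\end{proof}

\subsection{The weak Calabi flow}
For $\tau>0$ and $\f\in\Ec^2$, let $\Rc_\tau\f$ be the unique minimizer of $M+d(\cdot,\f)^2/2\tau$. The weak Calabi flow is $\f_t=\lim_m(\Rc_{t/m})^m\f_0$. We use the following facts \cite{May98,AGS08,Str14,BDL17}. The maps $\Rc_\tau$ and $\f_0\mapsto\f_t$ are $1$-Lipschitz, and the latter form a continuous semigroup. If $M(\f_0)<+\infty$, then for all $t\geq0$ and $w\in\Ec^2$,
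\begin{equation}\label{eq: EVI}
\tfrac12D^+d(\f_t,w)^2\leq M(w)-M(\f_t).
\end{equation}

\begin{lemma}\label{lem: relative}
If $(\psi_t)$ is a smooth solution of \eqref{eq: flow} and $M(\f_0)<+\infty$, then
$$
\tfrac12D^+d(\f_t,\psi_t)^2\leq-B(\f_t,\psi_t)\leq0.
$$
\end{lemma}

\begin{proof}
By \eqref{eq: first variation} and the continuity of $\ell$,
$$
\tfrac12d(\f_{t+h},\psi_{t+h})^2-\tfrac12d(\f_{t+h},\psi_t)^2=-h\int_Xs_{\psi_t}\ell_{\psi_t}(\f_t)\,\omega_{\psi_t}^n+o(h).
$$
Now add \eqref{eq: EVI} with $w=\psi_t$.
\end{proof}

\subsection{Monge-Amp\`ere equations}
For $q>1$, let $\Pc^q$ be the set of $u\in\Ec^2$ such that $\omega_u^n=f\omega^n$ with $f\in L^q$, and write $|u|_q=\|f\|_{L^q(\omega^n)}$. This quantity is lower semicontinuous for $d$. By Ko{\l}odziej's estimate and stability theorem (see \cite{Kol98,GZ17}), $\Pc^q\subset\Cc$ and the oscillation of $u$ is bounded in terms of $|u|_q$. Moreover, $u$ is a uniform limit of potentials $u_j\in\Hc$ with $|u_j|_q\to|u|_q$. We need a standard consequence.

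\begin{lemma}\label{lem: domination}
Fix $p>1$. Let $u,w\in\Cc$, $0\leq\e\leq1/2$ and $s\in\RR$. Let $f\geq0$ satisfy $m:=\|f\|_{L^p}\leq2^{-n-1}$. If
$$
\omega_u^n\leq\e^n\omega_w^n+f\omega^n\quad\text{on }\{u<\e w-s\},
$$
then $u\geq\e w-s-Cm^{1/n}$, where $C$ depends only on $\omega$ and $p$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Solve $\omega_v^n=(f/2m+b)\omega^n$ with $\sup v=0$, where $b\geq1/2$ is a normalizing constant. Then $v\geq-C$. The function $u'=\e w+(2m)^{1/n}v-s$ is $\omega$-psh, and $\omega_{u'}^n\geq\omega_u^n+m\omega^n$ on $\{u<u'\}$. By the comparison principle this open set has volume zero, so it is empty.
\end{proof}

The constant is uniform if $\omega$ is replaced by $\omega_\psi$, where $\psi$ is bounded in $C^2$ and $\omega_\psi\geq c\omega$. Finally, we recall the estimate of Chen and Cheng.

\begin{theorem}[\cite{CC1}]\label{thm: CC}
Let $\psi\in\Hc$ satisfy $\Delta_\psi F_\psi=\tr_\psi\eta-g$, where $\eta$ is a smooth closed real $(1,1)$-form and $g$ is a smooth function. For every $p<+\infty$,
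$$
\|\psi-\sup\psi\|_{W^{4,p}}\leq C,\qquad\omega_\psi\geq C^{-1}\omega,
$$
where $C$ depends only on $\omega$, $p$ and upper bounds for $\Ent(\psi|0)$, $\sup|g|$ and $\sup|\eta|_\omega$.
\end{theorem}

\section{The volume form along the weak flow}\label{sect: volume}

In this section the class $\{\omega\}$ is arbitrary. Our aim is the following estimate.

\begin{prop}\label{prop: Lq}
Let $1<q\leq1+\frac1{16n}$ and $\f_0\in\Pc^q$. Then $\f_t\in\Pc^q$ and
$$
\log|\f_t|_q\leq C(1+t),\qquad t\geq0,
$$
where $C$ depends only on $\omega$, $q$ and upper bounds for $|\f_0|_q$ and $|\sup\f_0|$.
\end{prop}

\subsection{A convex functional}
Set $a=q-1$. Fix $\kappa$ so large that $\beta:=\Ric(\omega)+\kappa\omega$ is a K\"ahler form whose bisectional curvature is at most $a/4$ in absolute value. For $\psi\in\Hc$ define
$$
h=F_\psi-\kappa\psi,\qquad G=e^{ah},\qquad\Phi(\psi)=\int_XG\,\omega_\psi^n.
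$$
The differential of $\Phi$ is
\begin{equation}\label{eq: dPhi}
d\Phi_\psi(v)=\int_Xv\,\big((1+a)\Delta_\psi G-a\kappa G\big)\,\omega_\psi^n.
\end{equation}

\begin{lemma}\label{lem: dissipation}
There is $C_0=C_0(\omega,a)$ such that $d\Phi_\psi(s_\psi)\leq C_0\Phi(\psi)$ for all $\psi\in\Hc$.
\end{lemma}

\begin{proof}
Traces, norms and covariant derivatives refer to $\omega_\psi$, and we compute in unitary frames. Write $\av{v}=\int_XvG\,\omega_\psi^n$. For a real $(1,1)$-form $\alpha$ set $\alpha[h]=\alpha_{i\bar j}h_{\bar i}h_j$. Define
$$
R=\Ric(\omega_\psi)+\kappa\omega_\psi,\qquad H=dd^ch=\beta-R,\qquad b=\tr\beta,\qquad\nu=\frac a{1-a}.
$$
If $\alpha$ is closed, Stokes' theorem gives
\begin{equation}\label{eq: Stokes}
\frac1a\int_X\tr\alpha\,\Delta G\,\omega_\psi^n=\frac1a\int_X\langle\alpha,dd^cG\rangle\,\omega_\psi^n=\av{\langle\alpha,H\rangle+a\,\alpha[h]}.
\end{equation}
Since $\tr R-S_\psi$ is constant, it follows that
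\begin{equation}\label{eq: start}
\frac1a\int_XS_\psi\,\Delta G\,\omega_\psi^n=\av{-|R|^2+\langle R,\beta\rangle+aR[h]}.
\end{equation}
We bound the last two terms by two Bochner formulas.

\smallskip
\emph{The term $R[h]$.} Let $N_{ij}=h_{ij}+ah_ih_j$. Then $GN_{ij}=\nabla_j(Gh_i)$ and
$$
\nabla_{\bar j}N_{ij}=(\Delta h)_i+\Ric_{i\bar k}h_k+aH_{i\bar j}h_j+ah_i\Delta h.
$$
Integrating by parts twice, we obtain
$$
0\leq\av{|N|^2}=-\av{h_i\overline{\nabla_{\bar j}N_{ij}}}=\av{(\Delta h)^2-\Ric[h]-aH[h]}.
$$
Now $\Ric[h]+aH[h]=(1-a)R[h]+a\beta[h]-\kappa|\partial h|^2$, and $a\av{|\partial h|^2}=-\av{\Delta h}$. Hence
\begin{equation}\label{eq: Bochner 1}
\av{aR[h]}\leq\av{\nu(\Delta h)^2-\nu a\,\beta[h]-\tfrac{\kappa}{1-a}\Delta h}.
\end{equation}

\smallskip
\emph{The term $\langle R,\beta\rangle$.} Consider the identity map $(X,\omega_\psi)\to(X,\beta)$. Let $\xi_i$ be its first derivatives, and let $\xi_{ij}=\xi_{ji}$ be its second covariant derivatives. Then $\beta_{i\bar j}=\langle\xi_i,\xi_j\rangle$ and $b_i=\langle\xi_{ij},\xi_j\rangle$. The Chern-Lu formula \cite{Lu68} reads
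$$
\Delta b=|\xi_{ij}|^2+\langle\Ric,\beta\rangle-\mathcal K,\qquad|\mathcal K|\leq\tfrac a4b^2,
$$
where $\mathcal K$ is a trace of the curvature of $\beta$. We also have
$$
0\leq|\xi_{ij}+a(h_i\xi_j+h_j\xi_i)|^2=|\xi_{ij}|^2+4a\re\langle\partial b,\partial h\rangle+2a^2\big(b|\partial h|^2+\beta[h]\big).
$$
Set $Y=a^{-1}\int b\,\Delta G\,\omega_\psi^n$. Then
$$
\av{\Delta b}=aY,\qquad\av{\re\langle\partial b,\partial h\rangle}=-Y,\qquad a\av{b|\partial h|^2}=Y-\av{b\Delta h}.
$$
Integrating the previous inequality against $G\omega_\psi^n$ therefore gives
$$
0\leq-aY+\av{-\langle\Ric,\beta\rangle+\mathcal K-2ab\Delta h+2a^2\beta[h]}.
$$
By \eqref{eq: Stokes}, $Y=\av{\langle\beta,H\rangle+a\beta[h]}$. Hence
\begin{equation}\label{eq: Bochner 2}
\av{\langle R,\beta\rangle}\leq\av{-a\langle\beta,H\rangle-2ab\Delta h+a^2\beta[h]+\tfrac a4b^2+\kappa b}.
\end{equation}

\smallskip
Insert \eqref{eq: Bochner 1} and \eqref{eq: Bochner 2} in \eqref{eq: start}. The coefficient of $\beta[h]\geq0$ is $a^2-\nu a<0$, so this term can be dropped. We get
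$$
\frac1a\int_XS_\psi\,\Delta G\,\omega_\psi^n\leq\av{-Q+\tfrac a4b^2+C(b+|R|)},
$$
where $Q=|R|^2+a\langle\beta,H\rangle+2ab\Delta h-\nu(\Delta h)^2$. We have $\langle\beta,H\rangle\geq-b|R|$, $\Delta h=b-\tr R$ and $|\tr R|\leq\sqrt n|R|$. Also $\nu-a=a\nu$ and $\nu\leq\frac{16}{15}a\leq\frac1{15n}$. Therefore
\begin{align*}
Q&\geq|R|^2-ab|R|+(2a-\nu)b^2+2a\nu\,b\tr R-\nu(\tr R)^2\\
&\geq\tfrac{14}{15}(|R|^2+ab^2)-\tfrac{17}{15}ab|R|\ \geq\ \tfrac12|R|^2+\tfrac34ab^2.
\end{align*}
Since $|s_\psi|\leq C(1+|R|)$, formula \eqref{eq: dPhi} now yields
$$
d\Phi_\psi(s_\psi)\leq\av{-\tfrac a2(|R|^2+ab^2)+C(1+b+|R|)}\leq C_0\Phi(\psi).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem: convex}
For $\f,\psi\in\Hc$ we have $\Phi(\f)\geq\Phi(\psi)+d\Phi_\psi(\ell_\psi(\f))$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the solution of \eqref{eq: eps geodesic} joining $\psi$ to $\f$. Set $F=F_{\gamma_t}$ and $c=\ddot\gamma-|\partial\dot\gamma|^2=\e e^{-F}$. Write $t=z+\bar z$, and view $\gamma$, $h$ and $G$ as functions on the product of $X$ with a strip. Set $\Omega=\omega+dd^c\gamma$. The vector field $V=\partial_z-\nabla^{1,0}\dot\gamma$ is $\Omega$-orthogonal to the fibres, and $\Omega(V,\bar V)=c$. Integrating $dd^cG\wedge\Omega^n$ along the fibres gives
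$$
\frac{d^2}{dt^2}\Phi(\gamma_t)=\int_X\big(dd^cG(V,\bar V)+c\,\Delta G\big)\,\omega_{\gamma_t}^n,
$$
where $\Delta$ is the fibrewise Laplacian.

We have $dd^cG\geq aG\,dd^ch$ and $dd^ch=\Theta+\beta-\kappa\Omega$, where $\Theta=dd^c\log\det(\omega_{\gamma_t})$ on the product. Moreover $\Theta(V,\bar V)\geq\Delta c$. To see this, let $U$ be a local potential of $\Omega$. Choose normal coordinates on the fibre at the given point, and translate them linearly in $z$ so that $U_{z\bar j}=0$ there. Then $V=\partial_z$ at this point, and
$$
\Theta_{z\bar z}=U_{k\bar kz\bar z}-|U_{z\bar jk}|^2,\qquad\Delta c=U_{z\bar zk\bar k}-|U_{z\bar jk}|^2-|U_{z\bar j\bar k}|^2.
$$
As $\beta\geq0$, we conclude that
$$
\frac{d^2}{dt^2}\Phi(\gamma_t)\geq\int_Xc\,\big((1+a)\Delta G-a\kappa G\big)\,\omega_{\gamma_t}^n.
$$

The uniform bounds on $\gamma$ give $G\leq Ce^{aF}\leq C$, $c\leq C$ and $|\partial\gamma_t|^2\omega_{\gamma_t}^n\leq C\omega^n$. Hence $\int cG\,\omega_{\gamma_t}^n=O(\e)$, and
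\begin{align*}
\int_Xc\,\Delta G\,\omega_{\gamma_t}^n&=a\e\int_Xe^{-F}G\re\langle\partial F,\partial F-\kappa\partial\gamma_t\rangle\,\omega_{\gamma_t}^n\\
&\geq-C\e\int_Xe^{(a-1)F}\omega^n=-C\e^a\int_Xc^{1-a}\omega^n\geq-C\e^a.
\end{align*}
Thus $\Phi(\f)\geq\Phi(\psi)+d\Phi_\psi(\dot\gamma_0)-C\e^a$. Now let $\e\to0$.
\end{proof}

\subsection{Regularity of the time steps}
The weak flow need not be smooth, so we apply these two lemmas to its discrete approximations.

\begin{prop}\label{prop: resolvent}
Let $\f\in\Hc$ and $\tau>0$. There is a sequence $\psi_j\in\Hc$, bounded in $W^{4,p}$ for all $p<+\infty$ and with $\omega_{\psi_j}\geq c\omega$ for some $c>0$, such that
$$
\sup_X|\tau s_{\psi_j}+\ell_{\psi_j}(\f)|\to0\qquad\text{and}\qquad d(\psi_j,\Rc_\tau\f)\to0.
$$
\end{prop}

\begin{proof}
Solve $\Delta_\omega f_0=S(\omega)-\bar S$, and set $\chi=\lambda\omega+dd^cf_0$ with $\lambda$ so large that $\chi>0$. Let $J_\chi$ be the functional with differential $v\mapsto\int v(\tr_\psi\chi-n\lambda)\omega_\psi^n$ and $J_\chi(0)=0$. It is convex along geodesics \cite{Chen00b}, and differs from $\lambda(I-J)$ by a bounded term, where $I$ and $J$ are based at $0$. Recall that $I-J\geq J/n$ and $d_1(0,\cdot)\leq C(1+J+|E|)$. Recall also that $M\geq\Ent(\cdot|0)-C_1d_1(0,\cdot)-C_1$ for some $C_1>0$. Increasing $\lambda$, we can thus assume that
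\begin{equation}\label{eq: coercive}
J_\chi+\tfrac12E^2\geq2C_1d_1(0,\cdot)-C.
\end{equation}
For $\theta\in[0,1]$ and $\e>0$ consider the equation
\begin{equation}\label{eq: homotopy}
s_\psi=(1-\theta)\big(\tr_\psi\chi-n\lambda+E(\psi)\big)-\frac\theta\tau P_\e\ell_\psi(\f).
\end{equation}
It can be written $\Delta_\psi F_\psi=\tr_\psi\eta-g$, where
$$
\eta=\Ric(\omega)-(1-\theta)\chi,\qquad g=\bar S+(1-\theta)(E(\psi)-n\lambda)-\frac\theta\tau P_\e\ell_\psi(\f).
$$

\smallskip
\emph{Step 1: a priori estimates.} Let $\psi\in\Hc$ solve \eqref{eq: homotopy}, write $\ell=\ell_\psi(\f)$, and assume that $\sup|P_\e\ell-\ell|\leq1$. The constants below do not depend on $\psi$, $\theta$ or $\e$.

The functional $N_\theta=M+(1-\theta)(J_\chi+E^2/2)$ is convex along the geodesic from $\psi$ to $\f$. Its subgradient inequality and \eqref{eq: homotopy} give
$$
N_\theta(\f)\geq N_\theta(\psi)+\frac\theta\tau\int_X\ell\,P_\e\ell\;\omega_\psi^n\geq N_\theta(\psi)+\frac\theta\tau\big(d(\psi,\f)^2-d(\psi,\f)\big).
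$$
Together with \eqref{eq: coercive}, this bounds $\Ent(\psi|0)$ and $d_1(0,\psi)$, and hence $|E(\psi)|$ and $|\sup\psi|$. By \eqref{eq: ell bounds} we get $\ell\geq-C$, so $g\leq C$. Thus $F=F_\psi$ satisfies $\Delta_\psi F\geq-C-A\tr_\psi\omega$, with a uniform $A\geq1$.

We next bound $\psi$ from below, following \cite{CC1}. Solve
$$
\omega_w^n=c'(1+F^2)^{1/2}\omega_\psi^n,\qquad\sup w=0.
$$
The normalizing constant $c'$ is bounded below, by the entropy bound. Fix a uniform $\alpha\in(0,1)$ with $\int e^{-2\alpha w}\omega^n\leq C$, and set $\sigma=\alpha/(A+1)$. Distinguishing large and small values of $F$, we see that $\omega_\psi^n\leq\sigma^n\omega_w^n+C\omega^n$. Since $\vol\{\psi<-s\}\leq C/s$, Lemma \ref{lem: domination} with $s$ large gives $\psi\geq\sigma w-C$. By the arithmetic-geometric mean inequality,
$$
\Delta_\psi\big(F+\alpha w-(A+1)\psi\big)\geq-C+\alpha n(c'|F|)^{1/n}.
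$$
At a maximum point of $F+\alpha w-(A+1)\psi$ we thus have $F\leq C$, and also $\alpha w-(A+1)\psi\leq C$. It follows that $F\leq C-\alpha w$ on $X$. Hence $e^F$ is bounded in $L^2$, and $|\psi|\leq C$.

Now \eqref{eq: ell bounds} gives $|g|\leq C$. By Theorem \ref{thm: CC}, $\psi$ is bounded in every $W^{4,p}$, and for a uniform $\Lambda>1$ it lies in the open set
$$
\Oc=\{\psi\in C^{3,1/2}(X)\;|\;\|\psi\|_{C^{3,1/2}}<\Lambda,\ \omega_\psi>\Lambda^{-1}\omega\}.
$$

\smallskip
\emph{Step 2: existence.} For $\psi\in\overline\Oc$, solve successively
$$
(\Delta_\psi-1)\tilde F=\tr_\psi\eta-g-F_\psi,\qquad\omega_u^n=e^{u+\tilde F-\psi}\omega^n,
$$
and set $\mathcal T_\theta(\psi)=u$. By Schauder theory, $\tilde F$ is bounded in $C^{3,1/2}$. By the Aubin-Yau theorem, $u$ is unique and bounded in $C^{5,1/2}$. Using Lemma \ref{lem: log}, we see that $\mathcal T$ is continuous and compact on $[0,1]\times\overline\Oc$. Its fixed points are the solutions of \eqref{eq: homotopy}, and they are smooth by elliptic regularity.

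Since $\overline\Oc$ is compact in $C^2$, Lemma \ref{lem: log} shows that $P_\e\ell_\psi(\f)-\ell_\psi(\f)\to0$ uniformly on $X\times\overline\Oc$ as $\e\to0$. For small $\e$, Step 1 therefore excludes fixed points on $\partial\Oc$.

For $\theta=0$, the function $\psi=0$ is a solution. Any solution has $E(\psi)=0$, as one sees by integrating the equation, and is a $\chi$-twisted cscK potential. Since $\chi>0$ the solution is unique \cite{BB17}. The linearization of the equation at $0$ is, up to sign, the Hessian of $N_0$, namely
$$
v\mapsto\int_X\big(|v_{ij}|^2+\chi_{i\bar j}v_{\bar i}v_j\big)\omega^n+\Big(\int_Xv\,\omega^n\Big)^2.
$$
This form is positive definite, so ${\rm id}-d\mathcal T_0(0)$ is injective. The Leray-Schauder degree of ${\rm id}-\mathcal T_\theta$ on $\Oc$ is thus $\pm1$, and \eqref{eq: homotopy} has a solution for $\theta=1$. Letting $\e\to0$, we obtain a sequence $\psi_j$ with the required bounds and with $\e_j:=\sup|\tau s_{\psi_j}+\ell_{\psi_j}(\f)|\to0$.

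\smallskip
\emph{Step 3: the limit.} By \eqref{eq: B}, \eqref{eq: contraction} and \eqref{eq: ell moments}, every $u\in\Ec^2$ satisfies
$$
M(u)+\frac{d(u,\f)^2}{2\tau}\geq M(\psi_j)+\frac{d(\psi_j,\f)^2}{2\tau}+\frac{d(\psi_j,u)^2-2\e_jd(\psi_j,u)}{2\tau}.
$$
Taking $u=\Rc_\tau\f$ gives $d(\psi_j,\Rc_\tau\f)\leq2\e_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Lq}]
By approximation, contraction and semicontinuity we can assume $\f_0\in\Hc$. Note that $\Phi(\f_0)$ is bounded in terms of the data.

Let $\f\in\Hc$, and let $\psi_j$ be given by Proposition \ref{prop: resolvent}. The densities in \eqref{eq: dPhi} are bounded in $L^1$ along this sequence. Lemmas \ref{lem: convex} and \ref{lem: dissipation} thus give
$$
\Phi(\f)\geq\Phi(\psi_j)-\tau\,d\Phi_{\psi_j}(s_{\psi_j})-o(1)\geq(1-C_0\tau)\Phi(\psi_j)-o(1).
$$
Apply this $m$ times with $\tau=t/m$, for $m$ large, and recall that $\Rc_\tau$ is $1$-Lipschitz. We obtain $u_m\in\Hc$ with
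$$
d(u_m,(\Rc_{t/m})^m\f_0)\leq1/m,\qquad\Phi(u_m)\leq(1-C_0t/m)^{-m}\Phi(\f_0)+1.
$$
In particular $u_m\to\f_t$. By \eqref{eq: EVI} and \eqref{eq: B}, $\frac12D^+d(\f_t,0)^2\leq Cd(\f_t,0)$. Hence $d(\f_t,0)\leq C(1+t)$, and $\sup u_m\leq C(1+t)$ for large $m$. Since $|u_m|_q^q\leq e^{a\kappa\sup u_m}\Phi(u_m)$, the proposition follows by semicontinuity.
\end{proof}

\section{Regularity near a smooth solution}\label{sect: regularity}

We need a version of Theorem \ref{thm: stability} in which the $L^q$ norm may be exponentially large compared with a power of $1/\delta$.

\begin{lemma}\label{lem: sup}
Fix $q>1$, and let $\psi$ range in a $C^2$-bounded subset of $\Hc$ on which $\omega_\psi\geq c\omega$. There are $\delta_0,C>0$ such that, if $\f\in\Pc^q$ and $0<\delta\leq\delta_0$ satisfy
$$
d(\f,\psi)\leq\delta,\qquad\log|\f|_q\leq\delta^{-1/(2n+4)},
$$
then $\sup_X|\f-\psi|\leq C\delta^{1/(n+2)}$.
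\end{lemma}

\begin{proof}
Set $u=\f-\psi$ and $r=\delta^{1/(n+2)}$. Then $dd^cu\geq-C\omega$, and $\|u\|_{L^2}\leq Cr^{n+2}$ by \eqref{eq: I2}. On a coordinate ball of radius $2r$, the function $z\mapsto r^{-2}u(rz)+C|z|^2$ is psh on $\{|z|<2\}$, with bounded $L^2$ norm. On $\{|z|<1\}$ it is therefore bounded above and uniformly exponentially integrable \cite{GZ17}. Summing over a cover with bounded overlap, we find a uniform $\alpha>0$ such that
$$
u\leq Cr^2,\qquad\int_Xe^{-\alpha u/r^2}\omega^n\leq C.
$$
Write $\omega_\f^n=f\omega_\psi^n$ and fix $p\in(1,q)$. By H\"older's inequality, for small $r$,
$$
\|f\mathbf 1_{\{u<-r\}}\|_{L^p}\leq C\exp\Big(r^{-1/2}-\Big(\frac1p-\frac1q\Big)\frac\alpha r\Big)\leq r^n.
$$
Lemma \ref{lem: domination}, applied to $\omega_\psi$ with $\e=0$ and $s=r$, gives $u\geq-Cr$.
\end{proof}

\begin{prop}\label{prop: regularity}
Let $(\psi_t)_{t\in[0,2]}$ be a smooth solution of \eqref{eq: flow}, and let $q>1$. There are $\delta_0,C_k>0$ with the following property. Let $(\f_t)$ be a weak Calabi flow such that, for some $0<\delta\leq\delta_0$,
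$$
d(\f_0,\psi_0)\leq\delta,\qquad\log|\f_t|_q\leq\delta^{-1/(2n+4)}\quad\text{for all }t\in[0,1].
$$
Then $(\f_t)_{t\in[1,2]}$ is a smooth solution of \eqref{eq: flow}, and $\|\f_t-\psi_t\|_{C^k}\leq C_k\delta^{1/2}$ on $[1,2]$.
\end{prop}

\begin{proof}
We use the local theory of \eqref{eq: flow}, which follows from parabolic Schauder estimates and the implicit function theorem (see \cite{CH08}). There is $\eta>0$ such that, for $r\in[0,1/2]$, every smooth potential within $\eta$ of $\psi_r$ in $C^{4,1/2}$ is the value at time $r$ of a smooth solution on $[r,2]$. Two such solutions satisfy
\begin{equation}\label{eq: Lipschitz}
\sup_{t\in[r,2]}\|\psi'_t-\psi''_t\|_{C^{4,1/2}}\leq C\|\psi'_r-\psi''_r\|_{C^{4,1/2}}.
\end{equation}
They are uniformly K\"ahler, and uniformly bounded in every $C^k$ on $[1,2]$.

Define
$$
\theta=\frac1{2n+10},\qquad\delta_j=\delta^{(1+\theta/4)^{j-1}},\qquad r_j=\delta_j^\theta\qquad(j\geq1).
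$$
For $\delta_0$ small we have $\sum r_j\leq1/2$ and $\sum\delta_j^{1/2}\leq2\delta^{1/2}$. Starting from $t_1=0$ and $\psi^1=\psi$, we construct times $t_{j+1}\in[t_j,t_j+r_j]$ and smooth solutions $\psi^j$ on $[t_j,2]$ such that
\begin{equation}\label{eq: induction}
d(\f_{t_j},\psi^j_{t_j})\leq\delta_j,\qquad\|\psi^{j+1}_{t_{j+1}}-\psi^j_{t_{j+1}}\|_{C^5}\leq C\delta_j^{1/2}.
\end{equation}
By \eqref{eq: Lipschitz} and the second inequality, all the $\psi^j$ stay within $C\delta^{1/2}<\eta/2$ of $\psi$. So the constants below do not depend on $j$.

Assume that $\psi^j$ has been constructed. By Lemma \ref{lem: relative}, $d(\f_t,\psi^j_t)\leq\delta_j$ for $t\geq t_j$. By the same lemma there is $t_{j+1}\in[t_j,t_j+r_j]$ at which $B(\f_t,\psi^j_t)\leq\delta_j^2/r_j$. At this time write
$$
\phi=\psi^j_{t_{j+1}},\qquad u=\f_{t_{j+1}}-\phi,\qquad\omega_{\phi+u}^n=f\omega_\phi^n.
$$
Lemma \ref{lem: Caccioppoli}, the inequality $T_0\leq I$ and \eqref{eq: entropy} give
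$$
\|du\|_{L^2}^2+\int_{\{f>2\}}f\,\omega_\phi^n\leq C\delta_j^2/r_j.
$$
Moreover $\|u\|_{L^2}\leq C\delta_j$ by \eqref{eq: I2}, and $\sup|u|\leq C\delta_j^{1/(n+2)}\leq Cr_j$ by Lemma \ref{lem: sup}.

Let $v=P_{r_j^2}u$. The usual estimates for the heat operator give
\begin{gather*}
\|v\|_{C^5}\leq Cr_j^{-n-5}\|u\|_{L^2}\leq C\delta_j^{1/2},\\
\|u-v\|_{L^2}^2\leq Cr_j^2\|du\|_{L^2}^2\leq Cr_j\delta_j^2,\qquad\sup|u-v|\leq Cr_j.
\end{gather*}
Hence $\phi+v\in\Hc$, and by \eqref{eq: I2},
$$
d(\phi+u,\phi+v)^2\leq C\|u-v\|_{L^2}^2+C\sup|u-v|^2\int_{\{f>2\}}f\,\omega_\phi^n\leq Cr_j\delta_j^2.
$$
For $\delta_0$ small, the right-hand side is at most $r_j^{1/2}\delta_j^2=\delta_{j+1}^2$. We let $\psi^{j+1}$ be the solution equal to $\phi+v$ at time $t_{j+1}$. This proves \eqref{eq: induction}.

On $[1,2]$ the solutions $\psi^j$ are uniformly K\"ahler and bounded in every $C^k$, and $d(\f_t,\psi_t^j)\leq\delta_j\to0$. So they converge smoothly to $\f_t$, which is therefore a smooth solution with uniform $C^k$ bounds. Interpolating these bounds with $\|\f_t-\psi_t\|_{L^2}\leq C\delta$ gives the last assertion.
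\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: stability}]
We can assume $q\leq1+\frac1{16n}$, and $\delta>0$. The bound on $d(\f_0,\psi_0)$ controls $|\sup\f_0|$. Proposition \ref{prop: Lq} then bounds $|\f_t|_q$ on $[0,1]$ independently of $\delta$. So Proposition \ref{prop: regularity} applies when $\delta$ is small.
\end{proof}

\section{Convergence of the flow}\label{sect: convergence}

\subsection{A lower bound for $B$}
Let $\kk$ be the finite dimensional space of real functions $v$ such that $\nabla_\omega^{1,0}v$ is holomorphic. It contains the constants. Orthogonality is understood in $L^2(\omega^n)$.

\begin{prop}\label{prop: gap}
There is $c_0>0$ such that every $u\in\Cc$ with $\ell_0(u)\perp\kk$ satisfies
$$
B(u,0)\geq\frac{c_0\,d(u,0)^2}{1+\sup|u|}.
$$
\end{prop}

\begin{proof}
It suffices to find $\eta\in(0,1)$ such that $B(u,0)\geq\eta\,d(u,0)^2$ whenever $\sup|u|\leq\eta$ and $\ell_0(u)\perp\kk$. Indeed, for general $u$ let $\gamma$ be the geodesic from $0$ to $u$, and let $s=\eta/(1+\sup|u|)$. Then $\sup|\gamma_s|\leq\eta$ and $\ell_0(\gamma_s)=s\ell_0(u)$. By convexity of $M$,
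$$
sB(u,0)\geq B(\gamma_s,0)\geq\eta s^2d(u,0)^2,
$$
which is the claim with $c_0=\eta^2$.

Suppose that no such $\eta$ exists. Then there is a sequence of potentials $u$, whose index we omit, such that
$$
\sup|u|\to0,\qquad\ell:=\ell_0(u)\perp\kk,\qquad\delta:=d(u,0)>0,\qquad B(u,0)=o(\delta^2).
$$
We use the notation of \eqref{eq: B formula} with $\psi=0$. By Lemma \ref{lem: Caccioppoli}, $\Ent+I=O(\delta^2)$. Hence $u/\delta$ is bounded in $W^{1,2}$, and along a subsequence it converges in $L^2$ to some $v\in W^{1,2}$. By \eqref{eq: ell bounds},
$$
\|u-\ell\|_{L^2}^2\leq2J\sup|u|=o(\delta^2).
$$
So $\ell/\delta\to v$ in $L^2$. It follows that $\|v\|_{L^2}=1$ and $v\perp\kk$. We now pass to the limit in the three terms of \eqref{eq: B formula}.

\smallskip
\emph{The entropy.} For smooth $w$, integration by parts gives
$$
\int_Xw(f-1)\omega^n=\int_Xu\,\Delta w\,\omega^n+O(I).
$$
Thus $(f-1)/\delta\to\Delta v$ as distributions. By \eqref{eq: entropy}, $\mathbf 1_{\{f\leq2\}}(f-1)/\delta$ is bounded in $L^2$, while $\int_{\{f>2\}}f\omega^n=O(\delta^2)$. Therefore $\Delta v\in L^2$, and since $\sup|u|\to0$,
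\begin{equation}\label{eq: I limit}
\delta^{-2}I\to-\int_Xv\,\Delta v\,\omega^n=\int_X|\partial v|^2\omega^n.
\end{equation}
Next, $f\log f-f+1\geq\delta w(f-1)-(e^{\delta w}-1-\delta w)$ for every smooth $w$. Dividing by $\delta^2$, passing to the limit and then letting $w\to\Delta v$ in $L^2$, we get
\begin{equation}\label{eq: Ent limit}
\liminf\delta^{-2}\Ent\geq\frac12\int_X(\Delta v)^2\omega^n.
\end{equation}

\smallskip
\emph{The energy terms.} Let $\Theta$ be one of the currents $\omega_u^k\wedge\omega^{n-1-k}$ or $\alpha\wedge\omega_u^k\wedge\omega^{n-2-k}$, where $\alpha$ is a K\"ahler form. Let $\Theta_0$ be its value for $u=0$. Since $u\to0$ uniformly, $\Theta\to\Theta_0$ weakly. For smooth $w$, positivity of $\Theta$ gives
$$
\int_Xdu\wedge d^cu\wedge\Theta\geq-2\delta\int_Xu\,dd^cw\wedge\Theta-\delta^2\int_Xdw\wedge d^cw\wedge\Theta.
$$
Integrating by parts, $\int u\,dd^cw\wedge(\Theta-\Theta_0)=O(I)$. Passing to the limit and then letting $w\to v$ in $W^{1,2}$, we obtain
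$$
\liminf\delta^{-2}\int_Xdu\wedge d^cu\wedge\Theta\geq\int_Xdv\wedge d^cv\wedge\Theta_0.
$$
By \eqref{eq: I limit}, the sum of the $\delta^{-2}T_k$ converges to the sum of these lower bounds. So each $\delta^{-2}T_k$ converges to $\frac1n\int|\partial v|^2\omega^n$. Applying the lower bound to $\alpha$ and to $C\omega-\alpha$, we see that $\delta^{-2}T_k(\alpha)$ converges too. By linearity in $\alpha$,
\begin{align}
\delta^{-2}J&\to\frac12\int_X|\partial v|^2\omega^n,\label{eq: J limit}\\
\delta^{-2}\sum_k(n-1-k)T_k(\Ric(\omega))&\to\frac12\int_X\big(S(\omega)|\partial v|^2-\Ric_{i\bar j}v_{\bar i}v_j\big)\omega^n.\label{eq: Ric limit}
\end{align}

\smallskip
\emph{The term $u-\ell$.} Let $\gamma$ be the geodesic from $0$ to $u$. Let $w$ and $\zeta\geq0$ be smooth functions, and set $Y=\nabla^{1,0}_\omega w$. Since $\gamma$ is a subgeodesic, we have in the sense of distributions
$$
\ddot\gamma_t-2\delta\re(Y\dot\gamma_t)+\delta^2\omega_{\gamma_t}(Y,\bar Y)\geq0.
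$$
Multiply by $(1-t)\zeta$ and integrate. With $\bar\gamma=\int_0^1\gamma_t\,dt$, this gives
$$
\int_X\zeta(u-\ell)\omega^n\geq2\delta\re\int_X\zeta\,Y(\bar\gamma)\,\omega^n-\delta^2\int_0^1(1-t)\int_X\zeta\,\omega_{\gamma_t}(Y,\bar Y)\,\omega^n\,dt,
$$
where the derivatives of $\gamma$ are understood weakly. Since $\ell/2\leq\bar\gamma\leq u/2$, we have $\bar\gamma/\delta\to v/2$ in $L^2$. Also $\gamma\to0$ uniformly. Passing to the limit and then letting $w\to v$, we find
$$
\liminf\delta^{-2}\int_X\zeta(u-\ell)\omega^n\geq\frac12\int_X\zeta|\partial v|^2\omega^n.
$$
Taking $\zeta=\max S(\omega)-S(\omega)$ and using \eqref{eq: J limit}, we deduce
\begin{equation}\label{eq: S limit}
\limsup\delta^{-2}\int_XS(\omega)(u-\ell)\omega^n\leq\frac12\int_XS(\omega)|\partial v|^2\omega^n.
\end{equation}

\smallskip
Insert \eqref{eq: Ent limit}, \eqref{eq: Ric limit} and \eqref{eq: S limit} in \eqref{eq: B formula}. Since $v\in W^{2,2}$, the Bochner formula gives
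$$
0=\lim\delta^{-2}B(u,0)\geq\frac12\int_X\big((\Delta v)^2-\Ric_{i\bar j}v_{\bar i}v_j\big)\omega^n=\frac12\int_X|v_{ij}|^2\omega^n.
$$
Thus $v\in\kk$. This contradicts $v\perp\kk$ and $\|v\|_{L^2}=1$.
\end{proof}

\subsection{Extremal potentials}
From now on the reference metric $\omega$ is extremal. We choose it to be cscK if the class contains such a metric.

For $g\in\Aut_0(X)$ define $g\cdot0\in\Hc$ by $\omega_{g\cdot0}=g^*\omega$ and $E(g\cdot0)=0$, and set $g\cdot u=g^*u+g\cdot0$. These maps, and the additions of constants, are isometries of $\Ec^2$ which change $M$ by a constant. They therefore preserve $B$ and commute with the smooth and the weak flow.

Let $K$ be the compact connected group of Hamiltonian isometries of $\omega$, and let $Z\subset\Aut_0(X)$ be its complexification. Define
$$
\Mc=\{g\cdot0+c\;|\;g\in Z,\ c\in\RR\}.
$$
This set consists of extremal potentials, and $Z\times\RR$ acts transitively on it. For $v\in\kk$, let $\rho^v_t$ be the flow of $\re\nabla^{1,0}v$. The curve $\gamma^v_t=\int_0^t(\rho_r^v)^*v\,dr$ is a smooth geodesic in $\Mc$ with initial velocity $v$. By the Cartan decomposition of $Z$, we have $\Mc=\{\gamma_1^v\;|\;v\in\kk\}$. Since $d(0,\gamma_1^v)=\|v\|_{L^2}$, closed balls in $\Mc$ are compact in $C^\infty$.

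As $\omega$ is extremal, $S(\omega)-\bar S\in\kk$. The corresponding one-parameter group $(\rho_t)$ is central in $Z$, because $S(\omega)$ is $K$-invariant. Consequently the Calabi flow starting from any $e\in\Mc$ is $t\mapsto\rho_t\cdot e$, and $(\rho_t)$ is generated by $\re\nabla^{1,0}S(\omega_e)$.

\subsection{Proof of the Main Theorem}
We can assume $q\leq1+\frac1{16n}$. Let $\delta(t)=d(\f_t,\Mc)$. This function is continuous, and nonincreasing by Lemma \ref{lem: relative}. Let $e(t)\in\Mc$ be a nearest point to $\f_t$.

Choose an element of $Z\times\RR$ which sends $e(t)$ to $0$, and apply it to the flow $(\f_{t+r})_{r\geq0}$. We obtain a weak flow $(u^t_r)_{r\geq0}$ with $d(u^t_0,0)=\delta(t)\leq\delta(0)$. Since $0$ is a nearest point of $\Mc$ to $u^t_0$, formula \eqref{eq: first variation} along the curves $\gamma^v$ shows that $\ell_0(u_0^t)\perp\kk$.

\smallskip
\emph{Step 1: the volume form.} We have $d(\f_t,\rho_t\cdot0)\leq d(\f_0,0)$, so $d(e(t),\rho_t\cdot0)\leq2d(\f_0,0)$. By homogeneity of $\Mc$ and compactness of its balls, $\omega_{e(t)}$ is uniformly equivalent to $\rho_t^*\omega$. By Gronwall's lemma, $e^{-Ct}\omega\leq\rho_t^*\omega\leq e^{Ct}\omega$. Proposition \ref{prop: Lq} therefore gives
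\begin{equation}\label{eq: moving Lq}
\log|u^t_r|_q\leq C_1(1+t),\qquad t\geq0,\ r\in[0,1].
\end{equation}

\smallskip
\emph{Step 2: $\sup|u_0^t|=o(t)$.} The potentials $u=u_0^t$ form a $d$-bounded set. So they are uniformly bounded above and satisfy \eqref{eq: Skoda}. Fix $\e>0$ and $p\in(1,q)$, and write $\omega_u^n=f\omega^n$. By H\"older's inequality, for every $A>0$,
$$
\|f\mathbf 1_{\{u<-\e t\}}\|_{L^p}\leq e^{C_1(1+t)}\big(C_Ae^{-A\e t}\big)^{1/p-1/q}.
$$
If $A$ is large enough, the right-hand side tends to $0$ as $t\to+\infty$. Lemma \ref{lem: domination} then gives $u\geq-\e t-1$ for large $t$.

\smallskip
\emph{Step 3: decay of the distance.} Compare the flow $(u_r^t)$ with the solution $r\mapsto\rho_r\cdot0$, which stays in $\Mc$. Lemma \ref{lem: relative} and Proposition \ref{prop: gap} give
\begin{equation}\label{eq: decay}
\tfrac12D^+\delta(t)^2\leq-B(u_0^t,0)\leq-\frac{c_0\,\delta(t)^2}{1+\sup|u_0^t|}.
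\end{equation}
By Step 2, for every $N$ the last term is at most $-N\delta(t)^2/t$ when $t$ is large. Hence $\delta(t)=O(t^{-N})$ for every $N$.

In particular $\delta(t)\leq t^{-(4n+8)}$ for large $t$. In view of \eqref{eq: moving Lq}, Lemma \ref{lem: sup} applies with $\psi=0$ and $\delta=t^{-(4n+8)}$. It shows that $\sup|u_0^t|\leq1$ for large $t$. Returning to \eqref{eq: decay}, we get
$$
\delta(t)\leq Ce^{-c_0t/2}.
$$

\smallskip
\emph{Step 4: the limit.} For $t'\geq t$ we have $d(\f_{t'},\rho_{t'-t}\cdot e(t))\leq\delta(t)$. Hence
$$
d\big(\rho_{-t'}\cdot e(t'),\rho_{-t}\cdot e(t)\big)\leq\delta(t')+\delta(t).
$$
So $\rho_{-t}\cdot e(t)$ converges to some $e\in\Mc$, and
$$
d(\rho_{-t}\cdot\f_t,e)\leq Ce^{-c_0t/2}.
$$

Consider the weak flow $r\mapsto\rho_{-t}\cdot\f_{t+r}$ and the smooth solution $r\mapsto\rho_r\cdot e$, which does not depend on $t$. As in Step 1, $\log|\rho_{-t}\cdot\f_{t+r}|_q\leq C(1+t)$ for $r\in[0,1]$. For all large $t$, Proposition \ref{prop: regularity} thus applies with $\delta=Ce^{-c_0t/2}$. It shows that $(\f_{t+r})_{r\in[1,2]}$ is a smooth solution of \eqref{eq: flow}, and that
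$$
\|\rho_{-t}\cdot\f_{t+1}-\rho_1\cdot e\|_{C^k}\leq C_ke^{-c_0t/4}.
$$
This proves (i), and (ii) with $\omega_\infty=\omega_e$. If $\omega$ is cscK, then so is $\omega_e$, and $\rho_t={\rm id}$. \qed

\end{document}
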